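\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}\newcommand{\OO}{\mathcal O}\newcommand{\PP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\mathfrak p}\newcommand{\fin}{\mathrm{fin}}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\haar}{\mu_{\mathrm{Haar}}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}
\title[Packets of periodic torus orbits]{The distribution of packets of periodic torus orbits in every degree}
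\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the limiting distribution of packets of periodic orbits of the diagonal group on $\PGL_n(\Z)\backslash\PGL_n(\R)$, for every $n$ and with no restriction on the fields, orders or local types. No mass escapes, and the packets equidistribute unless infinitely many of their orders share an irrational element. The same holds for any subcollection of volume $D^{1/2-o(1)}$ in a packet of discriminant $D$, and the exponent $1/2$ cannot be lowered. The proof combines divisor bounds with an equidistribution criterion deduced from Bourgain's projection theorem. We also give a conditional analogue for division algebras.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Periodic orbits and their packets}
Let $X_n=\PGL_n(\Z)\backslash\PGL_n(\R)$, viewed as the space of unimodular lattices of row vectors in $\R^n$, and let $H<\PGL_n(\R)$ be the diagonal group. We identify $\R^n$ with the algebra of diagonal matrices.

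Every periodic $H$-orbit is the orbit of a rescaled lattice $L\subset K$, where $K\subset\R^n$ is a totally real field of degree $n$, embedded by its real places. The \emph{order} of the orbit is $\OO=\{\xi\in\R^n:L\xi\subset L\}$, and its \emph{discriminant} is $D=\disc\OO$. Two lattices in $K$ are \emph{locally homothetic} if, at each prime $p$, their completions differ by a factor in $(K\otimes\Q_p)^\times$. The orbits coming from one local homothety class form a \emph{packet} $\PP$; see \cite[\S4.1]{ELMV1}. By the Brauer--Siegel theorem,
\begin{equation}\label{volume}
\vol(\PP)\asymp h_K\operatorname{Reg}_K\,[\widehat\OO_K^\times:\widehat\OO^\times]=D^{1/2+o(1)}.
\end{equation}
For a finite union $Y$ of periodic orbits, $\mu_Y$ denotes the volume measure on $Y$, scaled to have mass one.

There is one evident obstruction to equidistribution: the lattices stable under a fixed $\xi\in\R^n\setminus\Z$ form a proper closed subset of $X_n$. We call a sequence of orders $\OO_k\subset\R^n$ \emph{strict} if no $\xi\notin\Z$ belongs to infinitely many of them. Suppose that $K$ is \emph{primitive}, i.e.\ has no subfield other than $\Q$ and $K$. Then
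\begin{equation}\label{primitive}
D\le\disc\Z[\xi]\ll|\xi|^{n(n-1)}\qquad(\xi\in\OO\setminus\Z),
\end{equation}
so for primitive fields strictness just means $D_k\to\infty$.

\subsection{Earlier work}
Einsiedler, Lindenstrauss, Michel and Venkatesh considered collections of volume at least $D^\rho$, for $n\ge3$. They showed that a limit measure, \emph{if it has mass one}, gives weight at least $\rho/\bigl(2\binom{n+1}3\bigr)$ to periodic measures of groups larger than $H$ \cite[Theorem 5.1]{ELMV1}. They conjectured that limits of single orbits of such volume are algebraic \cite[Conjecture 1.11]{ELMV1}.

Whole packets equidistribute for $n=2$ by Duke's theorem \cite{Du,ELMV2}; see \cite{AE} for subcollections. The case $n=3$ was settled in \cite{ELMV3}. Khayutin \cite{Kh} and Wieser and Yang \cite{WY} obtained entropy bounds in higher degree. Three recent preprints of OpenAI prove equidistribution of whole packets in prime degree \cite{O1}, for invertible ideal classes in primitive quartic fields \cite{O2}, and for maximal orders in primitive sextic fields \cite{O3}. All these equidistribution theorems concern primitive fields.

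\subsection{Statement of the main results}

\subsubsection{The space of lattices.}
\begin{Theorem}\label{main}
Let $n\ge2$. For each $k$ let $Y_k\subset X_n$ be a union of periodic orbits from one packet, with order $\OO_k$ and discriminant $D_k\to\infty$. Suppose that
\begin{equation}\label{large}
\vol(Y_k)\ge D_k^{1/2-o(1)}.
\end{equation}
\begin{enumerate}
\item[(i)] Every weak$^*$ limit of the $\mu_{Y_k}$ has mass one. It is a finite convex combination of the invariant measures on periodic orbits of a group properly containing $H$. If each $Y_k$ is a single orbit, the combination has a single term.
\item[(ii)] $\mu_{Y_k}\to\haar$ if and only if $(\OO_k)$ is strict.
\end{enumerate}
\end{Theorem}

By \eqref{volume}, whole packets satisfy \eqref{large}. Thus the analogue of Duke's theorem holds in every degree. Under \eqref{large}, part (i) raises the weight in \cite[Theorem 5.1]{ELMV1} to $1$ and removes the assumption that no mass escapes.

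Applying (ii) to the orbits on which a test function has too large an average, and then to those on which it has too small an average, gives a statement about individual orbits.

\begin{Corollary}
For $\psi\in C_c(X_n)$ and $\varepsilon>0$ there is $\eta>0$ with the following property. In any packet of discriminant $D$ attached to a primitive field, the orbits with $|\mu_{xH}(\psi)-\haar(\psi)|>\varepsilon$ have total volume $\ll_{\psi,\varepsilon}D^{1/2-\eta}$.
\end{Corollary}

\subsubsection{The compact case.}
Let $\cR$ be a maximal order in a central division algebra over $\Q$ of degree $n$, split over $\R$. Packets on $\cR^\times\backslash\PGL_n(\R)$ are recalled in \S\ref{division}. Here our result is conditional.

\begin{Theorem}\label{compact}
Let $n\ge3$. Let $Y_k\subset\cR^\times\backslash\PGL_n(\R)$ be a union of orbits from one packet, attached to a primitive field $K_k$, with $D_k\to\infty$ and \eqref{large}. Suppose there is $c>0$ such that, for each $\varepsilon>0$ and all large $k$, at least $D_k^{c\varepsilon}$ primes $p\le D_k^\varepsilon$ are norms of ideals of $K_k$. Then $\mu_{Y_k}\to\haar$.
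\end{Theorem}

The hypothesis on primes holds if $K_k$ is fixed. By the explicit formula, it also holds if the $\zeta_{K_k}$ have a common zero-free half-plane $\Re s>\theta$ with $\theta<1$. Such a half-plane is announced for all number fields in the preprint \cite{Liu}. We have not verified that work and do not use it.

\subsubsection{A strong form of Linnik's principle.}
Put $G=\SL_n(\R)$, and let $A<G$ be the positive diagonal group. A measure $\mu$ on $X=\Gamma\backslash G$ lifts to a $\Gamma$-invariant measure $\tilde\mu$ on $G$. For $x=\Gamma g$ we write $\mu_x(B)=\tilde\mu(gB)$. For a nonempty proper subset $I\subset\{1,\dots,n\}$, consider the tube
\[
T_I(r)=\{g\in G:\ |g_{ij}|\le2\text{ for all }i,j,\quad |g_{ij}|\le2r\text{ if $I$ separates $i$ from $j$}\}.
\]
Given probability measures $\mu_k$ and scales $R_k\to\infty$, we say that a property of $x$ holds \emph{with high probability} if it holds on a set of $\mu_k$-measure $1-o(1)$. Our basic condition is:
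\begin{itemize}
\item[$(\mathrm T_I)$] There is $c>0$ such that, for each sufficiently small fixed $t>0$, we have $(\mu_k)_x\bigl(T_I(e^{-tR_k})\bigr)\le e^{-ctR_k}$ with high probability.
\end{itemize}

\begin{Theorem}\label{criterion}
Let $n\ge3$, let $\Gamma<G$ be any lattice, and let $\mu_k$ be $A$-invariant probability measures on $\Gamma\backslash G$. If, for some $R_k\to\infty$, condition $(\mathrm T_I)$ holds for every $I$, then $\mu_k\to\haar$.
\end{Theorem}

Linnik's principle \cite[Theorem 1.9]{ELMV1} turns non-concentration into positive entropy of the limit. Theorem \ref{criterion} identifies the limit. It needs no information at scales larger than $e^{-o(R_k)}$ and no tightness assumption.

\subsection{The exponent $1/2$ is optimal}
\begin{Theorem}\label{sharp}
Let $n\ge2$ and $\rho<1/2$. There are packets in $X_n$ whose orders form a strict sequence, and unions $Y_k$ of orbits in them with $\vol(Y_k)\ge D_k^\rho$, such that every weak$^*$ limit of the $\mu_{Y_k}$ has mass less than one.
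\end{Theorem}

These collections consist of many short orbits. The conjecture of \cite{ELMV1} on single orbits is proved here only in the range \eqref{large}. For other examples with loss of mass, see \cite[Theorem 1.10]{ELMV1} and \cite{Sh,SY}.

\subsection{The method and its sources}
Section \ref{arith} bounds the mass of tubes by counting the products $vv^*$ of a lattice vector and a dual vector. This device, with the partial traces of $vv^*$, appears in \cite{O3} for maximal orders. We use Poisson summation to treat arbitrary lattices. The paper \cite{O3} also exploits a product structure for conditional measures at intermediate resolutions, modelled on the high entropy method of Einsiedler and Katok \cite{EK}. It combines this with the measure classification of \cite{EKL} and with ideal counts that are sharp up to constants. Those counts use the absence of a quadratic subfield to exclude an exceptional zero.

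We need neither the classification of \cite{EKL} nor sharp counts. In Section \ref{dimension} we attach a dimension to each root, and use Bourgain's projection theorem to force these dimensions to equal $1$. For earlier uses of projection theorems to gain dimension, see \cite{BFLM,BH}. Losses of $D^{o(1)}$ are then harmless, which is why subcollections and imprimitive fields can be handled. Section \ref{invariance} converts full dimension into invariance, using entropy averages in the spirit of \cite{HS} and a spectral gap. Section \ref{distribution} proves Theorems \ref{main} and \ref{compact}, and Section \ref{examples} proves Theorem \ref{sharp}.

\section{The arithmetic of a packet}\label{arith}

This section contains the counting arguments needed for Theorem \ref{main}.

\subsection{Notation}
Implied constants may depend on $n$, and $|\cdot|$ is the sup norm on vectors and matrices. We write $a\lesssim b$ for $a\le D^{o(1)}b$. For instance $C^{\omega(D)}\lesssim1$, where $\omega$ counts prime factors.

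Put $f=[\OO_K:\OO]$, so that $D=f^2D_K$. Choose $L$ in its local homothety class with $\OO_KL=\OO_K$. Then $f\OO_K\subset L\subset\OO_K$, and the covolume $V=[\OO_K:L]D_K^{1/2}$ of $L$ is $D^{O(1)}$. For an idele $t\in\A_K^1$ of module one, put
\[
\Lambda_t=V^{-1/n}t_\infty\,(K\cap t_\fin^{-1}\widehat L),\qquad\text{so that}\qquad
\Lambda_t^*=V^{1/n}t_\infty^{-1}(K\cap t_\fin\widehat{L^*}).
\]
Here a star denotes the dual lattice. The map $t\mapsto\Lambda_t$ sends the Haar probability measure of $K^\times\backslash\A_K^1$ to $\mu_\PP$. Unfolding gives, for $\Phi\ge0$,
\begin{equation}\label{unfold}
\int\sum_{0\ne v\in\Lambda}\Phi(\Lambda,v)\,d\mu_\PP\asymp\frac1{h_K\operatorname{Reg}_K}\int_{t\in\A_K^1,\ t_\fin\in\widehat L}\Phi(\Lambda_t,V^{-1/n}t_\infty)\,d^\times t .
\end{equation}
The measure gives $\widehat\OO_K^\times$ mass one and is Lebesgue measure in logarithmic coordinates at infinity. Recall that $h_K\operatorname{Reg}_K=D_K^{1/2}D^{o(1)}$.

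We record two facts about the right-hand side. First, for given $t_\fin\in\widehat L$ we have $|Nt_\infty|\ge1$, so the $t_\infty$ with $|t_\infty|\le D^{O(1)}$ have measure $\lesssim1$. Second, let $d\ell$ be the additive Haar probability measure on $L_f=\prod_{p\mid f}L\otimes\Z_p$, and let $\|t\|$ be the module of $t$. On $L_f$ we have
\begin{equation}\label{local}
V\|t\|\,d^\times t=D_K^{1/2}\prod_{\p\mid f}(1-N\p^{-1})^{-1}\,d\ell\ \lesssim\ D_K^{1/2}\,d\ell .
\end{equation}

\begin{Lemma}\label{cusp}
For $0<\varepsilon\le1$, the lattices with a nonzero vector of length at most $\varepsilon$ have $\mu_\PP$-measure $\lesssim\varepsilon^n$.
\end{Lemma}
\begin{proof}
In \eqref{unfold} such a vector has $V\varepsilon^n\|t_\fin\|\ge1$. With $\sigma=1+1/\log D$, the measure is therefore
\[
\lesssim D_K^{-1/2}\int_{\widehat L}(V\varepsilon^n\|t\|)^\sigma d^\times t\lesssim D_K^{-1/2}\varepsilon^n\zeta_K(\sigma)\int_{L_f}V\|t\|\,d^\times t .
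\]
Now use \eqref{local} and $\zeta_K(\sigma)\le\zeta(\sigma)^n$.
\end{proof}

\subsection{Products of vectors and dual vectors}
A nonzero $v\in\Lambda\in\PP$ determines an integral ideal $\mathfrak a$ by $\OO_Kv=\mathfrak a\Lambda$. In \eqref{unfold}, this is the ideal of $t_\fin$. Call $v$ \emph{good} if, for all $\p\mid p\mid f$, we have $\ord_\p\mathfrak a=0$ when $p\ge2n$ and $\ord_\p\mathfrak a<n^2$ when $p<2n$. The $f$-part of $\mathfrak a$ then divides an integer $c_0$ depending only on $n$.

\begin{Lemma}\label{good}
There is $Z\lesssim1$ such that, for every $\Lambda\in\PP$ and every basis of $\Lambda$, some good vector has all its coefficients in $[1,Z]$.
\end{Lemma}
\begin{proof}
The condition at $\p$ fails on a sublattice of $p$-power index. Some vector has $\ord_\p\mathfrak a=0$, so this index is at least $p$ if $p\ge2n$, and at least $p^n$ otherwise. In both cases it is at least $2n$. At most $n$ primes lie over $p$, so good vectors have density at least $2^{-\omega(f)}$ by the Chinese remainder theorem. A sublattice of index $q$ in $\Z^n$ has $Z^n/q+O(Z^{n-1})$ points in $[1,Z]^n$, uniformly in the sublattice. Inclusion-exclusion gives at least $2^{-\omega(f)}Z^n-O(2^{n\omega(f)}Z^{n-1})$ good vectors.
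\end{proof}

For $\xi\in K$ let $q(\xi)$ be the index of $\{w\in L:\xi w\in L\}$ in $L$. Note that $q(\xi)\xi\in\OO$.

\begin{Proposition}\label{pairs}
For every Schwartz function $\varphi\ge0$ on $\R^n$,
\[
\int\sum_{\substack{v\in\Lambda\ \mathrm{good}\\ |v|\le D}}\ \sum_{\substack{v^*\in\Lambda^*\\ 0<|v^*|\le D}}\varphi(vv^*)\,d\mu_\PP(\Lambda)\ \lesssim\sum_{\xi\in c_0^{-1}\OO_K}\frac{|\widehat\varphi(\xi)|}{q(\xi)},
\]
uniformly in $\varphi$. Here $vv^*$ is the coordinatewise product.
\end{Proposition}
\begin{proof}
Apply \eqref{unfold}. The product $z=vv^*$ runs over nonzero elements of $K\cap t_\fin\widehat{L^*}$ with $|z|\le D^2$. Let $\mathfrak d$ be the different of $K$. The prime-to-$f$ part of $t_\fin$ divides $fz\mathfrak d$, an integral ideal of norm $D^{O(1)}$. By the divisor bound, integrating over this part and over $t_\infty$ costs a factor $\lesssim1$.

It remains to integrate over the good $t\in L_f$. Regard $t$ as a finite idele, equal to $1$ away from $f$, and put $L_t=K\cap t^{-1}\widehat L$. This lattice has covolume $V\|t\|$ and lies in $c_0^{-1}\OO_K$. By Poisson summation and \eqref{local}, our quantity is
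\[
\lesssim D_K^{-1/2}\int_{\rm good}\sum_{z\in L_t^*}\varphi(z)\,d^\times t\ \lesssim\int_{\rm good}\sum_{\xi\in L_t}|\widehat\varphi(\xi)|\,d\ell(t).
\]
If $\xi\in L_t$, then $\xi$ is integral away from $f$ and $\xi t\in L_f$. For such a $\xi$, the set of $t\in L_f$ with $\xi t\in L_f$ has measure $1/q(\xi)$.
\end{proof}

\subsection{The small subfield and the mass of tubes}\label{subfield}
Now take $Y=Y_k\subset\PP$ as in Theorem \ref{main}, and put $\mu=\mu_Y$. We usually omit the index $k$. By \eqref{volume} and \eqref{large}, $\mu\lesssim\mu_\PP$.

The successive minima $\lambda_j$ of $\OO$ satisfy $\lambda_1=1$ and $\prod\lambda_j\asymp D^{1/2}$. Pass to a subsequence along which each $\log\lambda_j/\log D$ converges, and let $d$ be the number of limits equal to zero. Then $1\le d<n$, and $\lambda_{d+1}\ge D^\beta$ for some fixed $\beta>0$. Let $F$ be the $\Q$-span of the first $d$ minimal vectors. It has a basis in $\OO$ of length $\lesssim1$, and
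\begin{equation}\label{gap}
|\xi|\ge D^\beta\qquad(\xi\in\OO\setminus F).
\end{equation}
For large $k$, products of basis vectors therefore lie in $F$, so $F$ is a subfield. The algebra $F\otimes\R$ consists of the vectors constant on the blocks of a partition $\Pi$ of $\{1,\dots,n\}$. All blocks have size $m=n/d\ge2$. We may assume that $\Pi$ does not depend on $k$.

By Lemma \ref{cusp} and lattice reduction, there is $Q\lesssim1$ such that, with high probability, $x$ and $x^*$ have dual bases of length at most $Q$. Call such a lattice $x$ \emph{low}.

\begin{Proposition}\label{tubes}
Let $x\in Y$ be low.
\begin{enumerate}
\item[(a)] If $I$ is not a union of blocks and $D^{-\beta/2}\le r\le1$, then $\mu_x(T_I(r))\lesssim r$.
\item[(b)] Fix $t,C>0$. Suppose that $g\in G$, $xg\in Y$, $|g|\le C$, and the entries of $g$ outside the blocks are at most $CD^{-t}$. If $k$ is large, then $g$ is block diagonal.
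\end{enumerate}
\end{Proposition}
\begin{proof}
(a) The map $g\mapsto xg$ has multiplicity $\lesssim1$ on $T_I(r)$, so it suffices to bound $\mu_\PP(xT_I(r))$. Fix a nonzero $v^*\in x^*$ with $|v^*|\le Q$. If $g\in T_I(r)$ and $xg\in\PP$, Lemma \ref{good} provides a good vector $vg$, where $v$ belongs to a fixed list of $\lesssim1$ vectors of length $\lesssim1$. We treat each $v$ separately.

Put $z=(vg)(v^*\,{}^tg^{-1})$, and let $e_I\in\R^n$ be the indicator of $I$. Then $\langle z,e_I\rangle=\langle v\,ge_Ig^{-1},v^*\rangle$ and $ge_Ig^{-1}=e_I+O(r)$. Hence, with $\tau=\langle vv^*,e_I\rangle$ and some $1\le Q_1\lesssim1$,
\[
|z|\le Q_1,\qquad|\langle z,e_I\rangle-\tau|\le Q_1r .
\]
Choose Schwartz functions $\varphi_0,\varphi_1\ge0$ on $\R^n$ and $\R$ that are at least $1$ on the unit ball and have Fourier transforms supported in it. Apply Proposition \ref{pairs} to
\[
\varphi(z)=\varphi_0(z/Q_1)\,\varphi_1\bigl((\langle z,e_I\rangle-\tau)/(Q_1r)\bigr).
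\]
We have $|\widehat\varphi|\le\int\varphi\lesssim r$, and $\widehat\varphi$ is supported within distance $1$ of the segment $[-1/r,1/r]e_I$. This region contains $O(1/r)$ points of $c_0^{-1}\OO_K$, because these points are $c_0^{-1}$-separated. Only $O(1)$ of them lie in $F$, because $e_I\notin F\otimes\R$. The others have $q(\xi)\gg rD^\beta$ by \eqref{gap}. The total is $\lesssim r(1+r^{-2}D^{-\beta})\ll r$.

(b) Let $\xi\in\OO$ run over the short basis of $F$. Then $g\xi g^{-1}-\xi$ maps $x$ into itself and has size $\lesssim D^{-t}$. Since $x$ is low, it vanishes.
\end{proof}

\subsection{Blocks of size two}
When $m=2$ the projection argument of Section \ref{dimension} is not available inside a block. We use instead a version of Linnik's basic lemma that is uniform in $F$; compare \cite{ELMV2,WY}. Let $W(r)$ be the set of block diagonal $g\in G$ with $|g|\le2$ and with off-diagonal entries at most $2r$.

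\begin{Proposition}\label{basic}
If $m=2$ and $r$ is small, then $\int\mu_x(W(r))\,d\mu(x)\lesssim r^n+D^{-1/2}$.
\end{Proposition}
\begin{proof}
Let $\cN(x)$ count the cosets of the diagonal group that contain some $g\in W(r)$ with $xg\in\PP$. Each coset contributes $\lesssim D^{-1/2}$ to $\mu_x(W(r))$. So it suffices to show that
\begin{equation}\label{basicgoal}
\int(\cN-1)\,d\mu_\PP\lesssim r^nD^{1/2}.
\end{equation}

\emph{Reduction.} Both $D_F$ and $e=[\OO_F:\OO\cap F]$ are $\lesssim1$. The map $\Lambda\mapsto\OO_F\Lambda$, suitably rescaled, commutes with block diagonal matrices. It sends $\mu_\PP$ to the measure on a packet whose order $\OO'$ satisfies $e\OO'\subset\OO\subset\OO'$, and it does not decrease $\cN$. We may thus assume that $\OO\supset\OO_F$. Then $\OO=\OO_F+\mathfrak c\OO_K$ for an ideal $\mathfrak c$ of $\OO_F$. Lattices with such a quadratic order are locally principal, so we take $L=\OO$. Let $\mathfrak D$ be the discriminant of $\OO$ over $\OO_F$; we have $\mathfrak c^2\mid\mathfrak D$ and $N\mathfrak D\le D$.

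\emph{Invariants of a coset.} Denote conjugation over $F$ by a bar, and fix $\delta\in K^\times$ with $\bar\delta=-\delta$. A coset counted by $\cN(\Lambda_t)$ is determined by $g\delta g^{-1}$. This map preserves $t_\infty K$ and induces an $F$-linear map of $K$, which we write as
\[
w\mapsto\delta(\alpha w+b\bar w),\qquad\alpha,b\in K .
\]
Its trace and determinant are those of $\delta$, so $\alpha\in F$ and $b\bar b=\alpha^2-1$. Put $b'=bt/\bar t\in\A_K$. Since $g\in W(r)$, we have $|b'_\infty|\ll r$ and $\alpha$ is close to $1$; hence $|\alpha-1|\ll r^2$. Only the trivial coset has $\alpha=1$.

At a prime $\p$ of $F$, write $\OO_\p=\OO_{F,\p}[\omega]$ and $\delta_\p=\omega-\bar\omega$, so that $\delta_\p^2$ generates $\mathfrak D_\p$. The map $w\mapsto\delta_\p(\alpha w+b'_\p\bar w)$ preserves $\OO_\p$. Evaluating at $1$ and $\omega$ shows that $\alpha\in\mathfrak D^{-1}$ and $\delta_\p^2b'_\p\in\OO_\p$.

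\emph{The contribution of one $\alpha\ne1$.} The possible $b$ form at most one coset of $\mathbf T(F)$, where $\mathbf T$ is the norm one torus of $K/F$. By Hilbert's Theorem 90, $t/\bar t$ is Haar distributed on
\[
\mathbf T(F)\backslash\mathbf T(\A_F)\cong K^\times\A_F^\times\backslash\A_K^\times .
\]
Give mass one to $U=\{u/\bar u:u\in\widehat\OO^\times\}$. The quotient then has volume $\asymp\vol(\PP)/(h_F\operatorname{Reg}_F)=D^{1/2+o(1)}$. After unfolding, the contribution of $\alpha$ is $\lesssim D^{-1/2}$ times the volume of the set of adeles $b'$ of norm $\alpha^2-1$ that obey the conditions above. The archimedean factor of this volume is $\lesssim1$, since all conjugates of $\alpha^2-1$ are at least $D^{-O(1)}$ in absolute value.

The factor at $\p$ is at most the number of $U_\p$-orbits of $\gamma\in\OO_\p$ with $\gamma\bar\gamma=\delta_\p^4(\alpha^2-1)$. Let $l$ be the valuation of this norm. Put $\mathfrak g=\mathfrak c+(\alpha-1)\mathfrak D$, $c=\ord_\p\mathfrak c$ and $j=\ord_\p\mathfrak g$. We claim that the $\gamma$ lie in at most $2(l+1)N\p^j$ classes modulo $\OO_\p^\times$.
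\begin{itemize}
\item If $j=c$, use that there are at most $l+1$ ideals $\gamma\OO_{K,\p}$ and that $[\OO_{K,\p}^\times:\OO_\p^\times]\le2N\p^c$.
\item If $j<c$, both $(\alpha\pm1)\mathfrak D$ have valuation $j$, so $l=2j$. Write $\gamma=a+\varpi^cw$ with $a\in\OO_{F,\p}$, $w\in\OO_{K,\p}$ and $\varpi$ a uniformizer. Then $\ord_\p a=j$. So $\varpi^{-j}\gamma$ lies in $(\OO_{F,\p}+\varpi^{c-j}\OO_{K,\p})^\times$, in which $\OO_\p^\times$ has index $N\p^j$.
\end{itemize}
Each class contains $O(1)$ of our $U_\p$-orbits, because $U_\p$ contains the square of every norm one unit of $\OO_\p$. If $\p\nmid\mathfrak D$ and $l=0$, there is at most one orbit in all. By the divisor bound, $\alpha$ contributes $\lesssim D^{-1/2}N\mathfrak g$.

\emph{Summation.} A fractional ideal $\mathfrak b$ of $F$ is $N\mathfrak b^{1/d}$-separated, so it has $O(r^{2d}/N\mathfrak b)$ \emph{nonzero} elements of size $O(r^2)$. Apply this to $\alpha-1\in\mathfrak g\mathfrak D^{-1}$ and sum over the $\lesssim1$ divisors $\mathfrak g$ of $\mathfrak c$. As $2d=n$, this gives \eqref{basicgoal}.
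\end{proof}

\section{Tubes and dimensions along root groups}\label{dimension}

In this section and the next, $\Gamma<G$ is any lattice, $\mu=\mu_k$ are $A$-invariant probability measures on $X=\Gamma\backslash G$, and $R=R_k\to\infty$. We assume that $(\mathrm T_I)$ holds for at least one $I$. Our goal here is to show that the mass of small boxes is governed by one exponent for each root, and to compute these exponents.

\subsection{Boxes}
Let $\cS$ be the cone of real arrays $s=(s_{ij})$ with $s_{ii}=0$ and $s_{il}\le s_{ij}+s_{jl}$ for all $i,j,l$. It is ordered entrywise and is closed under the maximum $\vee$. Write $\Sigma s=\sum s_{ij}$. The cone contains:
\begin{itemize}
\item $\partial h=(h_j-h_i)$, for $h\in\R^n$ taken modulo constants;
\item the arrays $s^I$ and $s^\Pi$, equal to $1$ on the pairs separated by a subset $I$ or a partition $\Pi$, and to $0$ elsewhere;
\item for a root $\alpha=(i,j)$, the array $w^\alpha$ equal to $0$ at $\alpha$ and to $1$ at the other roots.
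\end{itemize}
We write $e_\alpha$ for the coordinate vector at $\alpha$.

For $s\in\cS$ the norm $\|g\|_s=\max_i\sum_j|g_{ij}|e^{s_{ij}}$ is submultiplicative. Put
\[
B_s(C)=\{g\in G:\|g\|_s,\ \|g^{-1}\|_s\le C\},\qquad B_s=B_s(2).
\]
These sets are symmetric, and
\begin{gather*}
B_s(C)B_s(C')\subset B_s(CC'),\qquad e^hB_se^{-h}=B_{s+\partial h},\\
B_s(C)\cap B_{s'}(C)\subset B_{s\vee s'}(2C).
\end{gather*}
For $C>1$ the Haar measure of $B_s(C)$ is $\asymp_Ce^{-\Sigma s}$. Indeed, the set of matrices $[\frac12,2]\cdot B_s(C)$ lies in $\{\|g\|_s\le2C\}$ and contains $\{\|g-1\|_s\le\varepsilon\}$ for a small $\varepsilon=\varepsilon(C)$. By the usual packing argument, if $s\le s'$ then $B_s(C)$ is covered by $O_C(e^{\Sigma s'-\Sigma s})$ left translates of $B_{s'}(\sqrt2)$.

For measures $\mu,\nu$ on $X$ we have $\mu_{xg}(B)=\mu_x(gB)$ and, for $\Phi\ge0$,
\begin{equation}\label{transport}
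\iint\Phi(x,g)\,d\nu_x(g)\,d\mu(x)=\iint\Phi(yg,g^{-1})\,d\mu_y(g)\,d\nu(y),
\end{equation}
since both sides are integrals against $\tilde\mu\times\tilde\nu$ over $\Gamma\backslash(G\times G)$. Taking $\nu=\haar$, with the matching Haar measure $dq$ on $G$, gives
\begin{equation}\label{chart}
\iint\Phi(yq,q)\,d\mu_y(q)\,d\haar(y)=\iint\Phi(x,q)\,dq\,d\mu(x).
\end{equation}

\begin{Lemma}\label{boxes}
Let $s,s',s''\in\cS$, and let $E\subset X$ be a Borel set.
\begin{enumerate}
\item[(a)] If $s\le s'$, then $\displaystyle\int_E\frac{\mu_x(B_s(C))}{(\mu|_E)_x(B_{s'})}\,d\mu\ll_Ce^{\Sigma s'-\Sigma s}$.
\item[(b)] $\displaystyle\int\mu_x(B_0)^{-1}\,d\mu\ll1$.
\item[(c)] If $s''\le s$ and $s''\le s'$, then $\displaystyle\int\frac{\mu_x(B_s)\,\mu_x(B_{s'})}{\mu_x(B_{s\vee s'}(8))\,\mu_x(B_{s''}(8))}\,d\mu\le1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
All three parts rest on one remark: if $W^{-1}W\subset B$, then $\int_Wd\nu(g)/\nu(gB)\le1$ for every Radon measure $\nu$ on $G$.

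By \eqref{transport}, the integral in (a) is the $\mu$-average over $y$ of $\int_{B_s(C)}d\nu(g)/\nu(gB_{s'})$, with $\nu=(\mu|_E)_y$. Apply the remark to each set in the cover above. For (b), use \eqref{chart} with $q$ restricted to $W=B_0(\sqrt2)$.

For (c), apply \eqref{transport} to the factor $\mu_x(B_s)$, and note that $gB_{s''}(8)\supset B_{s''}(4)\supset gB_{s'}$ for $g\in B_s$. The integral is thus at most
\[
\int\frac1{\mu_y(B_{s''}(4))}\int_{g'\in B_{s''}(4)}\int_{g\in B_s\cap g'B_{s'}}\frac{d\mu_y(g)}{\mu_y(gB_{s\vee s'}(8))}\,d\mu_y(g')\,d\mu(y).
\]
The innermost integral is at most $1$ by the remark.
\end{proof}

\subsection{The exponents}
With $x$ distributed according to $\mu$, consider the random function
\[
J_x(s)=-R^{-1}\log\mu_x(B_{Rs}).
\]
By Lemma \ref{boxes}(a) and Markov's inequality, replacing $B_{Rs}$ by $B_{Rs}(C)$, for fixed $C\ge2$, changes $J_x(s)$ by an amount tending to zero in probability.

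\begin{Proposition}\label{linear}
Along a subsequence, the values of $J_x$ at the rational points of $\cS$ converge jointly in law to those of a random Lipschitz function $J$ on $\cS$. Almost surely there are $\kappa_{ij}\in[0,1]$, for $i\ne j$, such that
\[
J(\varepsilon s)/\varepsilon\longrightarrow\kappa\cdot s=\sum_{i\ne j}\kappa_{ij}s_{ij}\qquad(\varepsilon\downarrow0)
\]
uniformly on bounded subsets of $\cS$. Moreover $\kappa\cdot\partial h=0$ for all $h$, and $\kappa\cdot s^I>0$ whenever $(\mathrm T_I)$ holds.
\end{Proposition}
\begin{proof}
By Lemma \ref{boxes} and Markov's inequality, $J_x$ satisfies $J_x(0)\le0$ and
\begin{align}
0\le J(s')-J(s)&\le\Sigma s'-\Sigma s&&(s\le s'),\label{lip}\\
J(s\vee s')+J(s'')&\le J(s)+J(s')&&(s''\le s,s'),\label{submod}
\end{align}
up to errors tending to zero in probability. Condition $(\mathrm T_I)$ gives $J_x(ts^I)\ge ct$ with high probability. Since $t$ is arbitrarily small, \eqref{lip} shows that $J_x(0)\to0$ in probability. Hence each $J_x(s)$ is tight, and a subsequence converges in law.

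The limit satisfies \eqref{lip} and \eqref{submod} exactly. Comparing $s$ and $s'$ with $s\vee s'$ shows that it is Lipschitz, so it extends to $\cS$. By $A$-invariance, its law is invariant under $J\mapsto J(\cdot+\partial h)$. In particular $J(\partial h)=0$ for all $h$. The last two assertions will thus follow from differentiability at $0$. By this invariance and Fubini's theorem, it suffices to prove that each such $J$ is differentiable at $\partial h_0$ for almost every $h_0$.

Fix a root $\alpha=(i,j)$, and let $J_\alpha(s)\in[0,1]$ be the upper right derivative in the direction $e_\alpha$. It is defined at interior points of $\cS$, and at $\partial h+\theta w^\alpha$ for $\theta>0$. By \eqref{submod}, at such points
\begin{equation}\label{mono}
J_\alpha(s')\le J_\alpha(s)\qquad\text{if }s\le s'\text{ and }s_\alpha=s'_\alpha .
\end{equation}
Thus $\phi_\theta(h)=J_\alpha(\partial h+\theta w^\alpha)$ increases to a limit $\phi(h)$ as $\theta\downarrow0$.

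Define a surjective linear map $s\mapsto h(s)$ by $h(s)_l=(s_{il}-s_{lj})/2$. For interior $s$, the strict triangle inequalities show that $s-\partial h(s)$ vanishes at $\alpha$ and is positive at every other root. So \eqref{mono} gives
\[
\phi_\theta(h_0+\varepsilon h(s))\le J_\alpha(\partial h_0+\varepsilon s)\le\phi(h_0+\varepsilon h(s))
\]
for fixed $\theta$, bounded interior $s$, and small $\varepsilon$. Let $h_0$ be a Lebesgue point of $\phi$ and of all $\phi_{1/N}$, $N\ge1$. Then the middle term, as a function of $s$, tends to the constant $\phi(h_0)$ in $L^1$ on bounded sets.

For almost every $h_0$ this holds for all $\alpha$. The functions $J(\partial h_0+\varepsilon s)/\varepsilon$ are uniformly Lipschitz on the convex set $\cS$ and vanish at $0$, and their gradients tend to a constant in $L^1$ on bounded sets. By the Arzel\`a--Ascoli theorem they converge to a linear function.
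\end{proof}

\subsection{Commutators and projections}
We use Bourgain's projection theorem \cite{Bo} in the following form, which is the planar case of \cite[Theorem 1]{He}.

\begin{Theorem}[Bourgain]\label{bourgain}
Given $0<b<2$ and $\sigma>0$, there is $\varepsilon_0>0$ such that the following holds for small $\delta$. Let $P\subset\R^2$ and $\Theta\subset\R$ be $\delta$-separated subsets of fixed bounded sets, with $\#P\ge\delta^{-b+\varepsilon_0}$. Suppose that a ball of any radius $\rho\ge\delta$ contains at most a proportion $\delta^{-\varepsilon_0}\rho^\sigma$ of either set. Then for all but a proportion $\delta^{\varepsilon_0}$ of the $p\in\Theta$, and every $P'\subset P$ with $\#P'\ge\delta^{\varepsilon_0}\#P$, the set $\{r-pq:(q,r)\in P'\}$ has $\delta$-covering number at least $\delta^{-b/2-\varepsilon_0}$.
\end{Theorem}

\begin{Proposition}\label{commutator}
Almost surely the following holds for all distinct $i,j,l$: if $\kappa_{ij}>0$ and $0<\kappa_{il}+\kappa_{jl}<2$, then $\kappa_{il}>\kappa_{jl}$.
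\end{Proposition}

\begin{Corollary}\label{full}
Let $\Pi$ be a partition whose blocks have size at least $3$. Suppose that $(\mathrm T_I)$ holds whenever $I$ is not a union of blocks. Then almost surely $\kappa_{ij}=1$ for all $i\ne j$ in a common block.
\end{Corollary}

\begin{proof}[Proof of Corollary \ref{full} assuming Proposition \ref{commutator}]
Write $i\to j$ if $i=j$ or $\kappa_{ij}>0$. By the proposition, this relation is transitive. The identity $\kappa\cdot\partial h=0$ says that $\kappa$ is a circulation, so every edge lies on a directed cycle. Hence $\to$ is an equivalence relation. A class $I$ has $\kappa\cdot s^I=0$, so it is a union of blocks.

Now let $i,j,l$ be distinct elements of a block. If $\kappa_{il}+\kappa_{jl}<2$, the proposition gives both $\kappa_{il}>\kappa_{jl}$ and $\kappa_{jl}>\kappa_{il}$. Hence $\kappa_{il}=\kappa_{jl}=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{commutator}]
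Take $(i,j,l)=(1,2,3)$. It suffices to treat a fixed $\kappa$ in the support of the law of the exponents, with $a=\kappa_{12}>0$ and $b=\kappa_{13}+\kappa_{23}\in(0,2)$. For $t\in[0,1]^3$ with $t_3\le t_1+t_2$, let $s[t]\in\cS$ have entries $t_1,t_2,t_3$ at the roots $12,23,13$, and $1$ at all other roots.

Let $1/\eta$ be a large integer and $C_0$ a large constant. We only use $t\in(\eta\Z)^3$. Choose a sufficiently small rational $\varepsilon>0$, and put $\delta=e^{-\varepsilon R}$ and $B[t]=B_{\varepsilon Rs[t]}$. By Proposition \ref{linear} there is, for large $k$, a set $E$ of measure bounded below on which
\[
\mu_x(B[t](C))=\delta^{\kappa\cdot s[t]+O(\eta)}\qquad\text{for all $t$ and all }2\le C\le C_0 .
\]
By Lemma \ref{boxes}(a) there is $x_0\in E$ for which $E_0=\{g\in B[0]:x_0g\in E\}$ has $\mu_{x_0}(E_0)\ge\delta^\eta\mu_{x_0}(B[0])$. Put $\nu=\delta^{-\kappa\cdot s[0]}\mu_{x_0}$. Then $\nu(E_0)\ge\delta^{O(\eta)}$, and
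\begin{equation}\label{masses}
\nu(gB[t](C))=\delta^{\kappa_{12}t_1+\kappa_{23}t_2+\kappa_{13}t_3+O(\eta)}\qquad(g\in E_0).
\end{equation}

Each $g\in B[0]$ has the form $u\Delta+O(\delta)$. Here $\Delta$ is diagonal with entries of size $\asymp1$, and $u$ is unipotent with entries $p,q,r=O(1)$ at $12,23,13$ and no others off the diagonal. The corresponding entries of $u^{-1}u'$ are $p'-p$, $q'-q$ and $r'-r-p(q'-q)$. Up to constants, the condition $g'\in gB[t](O(1))$ therefore has the following meaning for $g,g'\in B[0]$:
\[
\begin{array}{ll}
t=(\tau,0,0):&\text{the values of $p$ agree to within $O(\delta^\tau)$;}\\
t=(0,\tau,\tau):&\text{the values of $(q,r)$ agree to within $O(\delta^\tau)$;}\\
t=(1,1,1):&\text{the values of $(p,q,r)$ agree to within $O(\delta)$;}\\
t=(1,0,1):&\text{the values of $(p,r-pq)$ agree to within $O(\delta)$.}
\end{array}
\]

Round the triples $(p,q,r)$ arising from $E_0$ to $(\delta\Z)^3$. Let $\mathcal E$ be the resulting set, and let $\Theta$ and $P$ be its projections to $p$ and to $(q,r)$. By \eqref{masses} and the third line,
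\[
\#\mathcal E\ge\delta^{-a-b+O(\eta)}.
\]
For $t\le t'$, \eqref{masses} also bounds the number of disjoint boxes $g'B[t']$ inside $gB[t](C_0)$, where $g,g'\in E_0$. By the first two lines, a ball of radius $\rho\ge\delta$ thus contains at most $\delta^{-O(\eta)}(\rho/\delta)^a$ points of $\Theta$ and at most $\delta^{-O(\eta)}(\rho/\delta)^b$ points of $P$. By the last line, the image of $\mathcal E$ under $(p,r-pq)$ has $\delta$-covering number at most $\delta^{-a-\kappa_{13}-O(\eta)}$.

Since $\mathcal E\subset\Theta\times P$, we get $\#\Theta=\delta^{-a+O(\eta)}$ and $\#P=\delta^{-b+O(\eta)}$. Also, for a proportion at least $\delta^{O(\eta)}$ of the $p\in\Theta$, the fibre of $\mathcal E$ over $p$ has at least $\delta^{O(\eta)}\#P$ points. Apply Theorem \ref{bourgain} with $\sigma=\min(a,b)$, taking $\eta$ small in terms of $\varepsilon_0$. It shows that the same covering number is at least $\delta^{-a-b/2-\varepsilon_0+O(\eta)}$. Hence $\kappa_{13}>b/2$, that is, $\kappa_{13}>\kappa_{23}$.
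\end{proof}

\section{From full dimension to invariance}\label{invariance}

Let $\Pi$ be a partition, and let $M<G$ be the product of the special linear groups of its blocks. Write $\lambda_x$ for the invariant probability measure on a periodic orbit $xM$.

\begin{Proposition}\label{invariant}
Suppose that:
\begin{enumerate}
\item almost surely $\kappa_\alpha=1$ for every root $\alpha$ of $M$;
\item for fixed $t,C>0$, with high probability all elements of $\operatorname{supp}\mu_x\cap B_{tRs^\Pi}(C)$ are block diagonal;
\item each $\mu_k$ is carried by finitely many $MA$-orbits, these consist of periodic $M$-orbits, and $M$ acts on the spaces $L^2_0(xM)$ with a spectral gap uniform in $x$ and $k$.
\end{enumerate}
Put $\nu_k=\int\lambda_x\,d\mu_k(x)$. Then $\mu_k-\nu_k\to0$ in the weak$^*$ topology.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{criterion} assuming Proposition \ref{invariant}]
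It suffices to prove convergence along a subsequence of any given subsequence. Take $\Pi$ with one block, so that $M=G$ and $\nu_k=\haar$. Then (1) is Corollary \ref{full}, (2) is vacuous, and (3) follows from property (T).
\end{proof}

Let $\mathcal L$ be the set of Borel functions $\psi:X\to[-1,1]$ with $|\psi(xg)-\psi(x)|\le|g-1|$ for all $x\in X$ and $g\in MA$. No continuity across $MA$-orbits is required.

\begin{Lemma}\label{root}
Assume (1) and (2), and let $u(\cdot)$ be the root group of a root $\alpha$ of $M$. Then $\int\bigl(\psi(xu(w))-\psi(x)\bigr)\,d\mu_k\to0$, uniformly for $\psi\in\mathcal L$ and bounded $w$.
\end{Lemma}
\begin{proof}
Denote the integrand by $\Psi$. Fix an integer $\ell\ge1$, a small $\eta>0$ and a large constant $C$. For a small rational $\varepsilon>0$, put $\delta=e^{-\varepsilon R}$, $s=3\varepsilon Rw^\alpha$ and $s'=s+\varepsilon Re_\alpha$. By (1) we can choose $\varepsilon$ so that, for large $k$,
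\begin{equation}\label{ratio}
\mu_x(B_{s'}(C))\le\delta^{1-\eta}\mu_x(B_s)
\end{equation}
outside a set of measure $\eta$.

Consider a flow box $\mathcal Q=\{q=\tau u(v)a\}$. Here $\tau$ ranges over the exponential of a small cube in the sum of the root spaces other than $\alpha$, $v\in[0,1)$, and $a$ ranges over a small box in $A$. Choose $(y,q)\in X\times\mathcal Q$ at random, with law proportional to $d\mu_y(q)\,d\haar(y)$. By \eqref{chart}, $x=yq$ has law $\mu$. By $A$-invariance, $a$ is independent of $(y,\tau,v)$.

Partition the $\tau$-cube into cubes of side $\asymp\delta^3$, and $[0,1)$ into dyadic intervals of length $2^{-j}$. Let $P_j(q)\subset\mathcal Q$ be the resulting cell of $q$, with no condition on $a$. Let $\mathcal F_j$ be the $\sigma$-algebra generated by $y$, $a$ and $P_j(q)$. Put $N=\lfloor\log_2(1/\delta)\rfloor$, so that $P_N(q)\subset qB_{s'}(C)$.

As $P$ runs over the cells of level $0$, the sets $PB_s$ lie in a fixed compact set. They have bounded overlap, as one sees by projecting to the quotient of $G$ by the group generated by $u(\R)$ and the diagonal matrices. So, by \eqref{chart}, the event $\mu_y(P_0(q))<\delta^\eta\mu_y(P_0(q)B_s)$ has probability $O(\delta^\eta)$. Together with \eqref{ratio}, this gives $\mu_y(P_N(q))\le\delta^{1-2\eta}\mu_y(P_0(q))$ with probability $1-O(\eta)$. Hence the conditional entropy, in bits, satisfies
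\[
\mathsf H(\mathcal F_N\mid\mathcal F_0)\ge(1-O(\eta))N .
\]
By the chain rule, some $j\le N$ has $\mathsf H(\mathcal F_{j+2\ell}\mid\mathcal F_j)\ge(1-O(\eta))2\ell$. By Pinsker's inequality, the law of the next $2\ell$ binary digits of $v$, given $\mathcal F_j$, is on average within $O(\sqrt{\eta\ell})$ of uniform in total variation.

Choose $b\in A$, in the direction of the coroot of $\alpha$, with $b^{-1}u(v)b=u(2^{j+\ell}v)$. Conjugation by $b^{-1}$ expands by at most $2^\ell/\delta$. For $q$ and a reference point $q_0$ in the same atom of $\mathcal F_j$, we therefore have
\[
yqb=yq_0b\;u(\chi(v-v_0))\,g',\qquad|g'-1|\ll_\ell\delta^2,
\]
where $\chi\asymp2^{j+\ell}$ is constant on the atom. By (2), outside a set of atoms of mass $o(1)$ we can choose $q_0$ so that $q_0^{-1}q$ is almost surely block diagonal. Then $g'\in MA$, and dropping $g'$ changes $\Psi$ by $o(1)$.

Thus the conditional mean of $\Psi(xb)$ equals the mean of $\Psi$ over a $u$-segment of length $\asymp2^\ell$, with average error $O(\sqrt{\eta\ell}+2^{-\ell})+o(1)$. The mean over the segment is $O(2^{-\ell})$, because $\Psi$ is a difference of two translates of $\psi$. Since $\mu$ is $b$-invariant,
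\[
\Bigl|\int\Psi\,d\mu\Bigr|\ll\sqrt{\eta\ell}+2^{-\ell}+o(1).
\]
Let $k\to\infty$, then $\eta\to0$, and finally $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{invariant}]
The group $MA$ is generated by $A$ and the root groups of $M$, and bounded translations by $MA$ preserve $\mathcal L$ up to a constant factor. So Lemma \ref{root} holds with $u(w)$ replaced by any $g\in MA$, uniformly on compact sets.

Let $\pi$ and $\chi$ be compactly supported probability measures on $MA$, with $\chi$ smooth. Averaging any Borel function bounded by $1$ against $\chi$ produces a bounded multiple of an element of $\mathcal L$. Hence $\|\mu*\pi*\chi-\mu*\chi\|\to0$ in total variation. Fix a smooth compactly supported probability measure $\phi$ on $MA$. Take $\pi=\phi$ and $\pi=\phi*\delta_g$, and let $\chi$ run through an approximate identity. We obtain
\[
\|\mu*\phi*\delta_g-\mu*\phi\|\to0,
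\]
uniformly for $g$ in compact subsets of $M$.

The measure $\nu=\nu_k$ is $MA$-invariant. By (3), $\mu*\phi$ has a density $\varrho$ with respect to $\nu$. Averaging $\mu*\phi$ along $M$-orbits gives $\nu*\phi=\nu$, so $\varrho$ has mean $1$ on almost every $M$-orbit. Since
\[
\|g\sqrt\varrho-\sqrt\varrho\|_{L^2(\nu)}^2\le\|g\varrho-\varrho\|_{L^1(\nu)}\to0,
\]
the spectral gap puts $\sqrt\varrho$ within $o(1)$ of an $M$-invariant function in $L^2(\nu)$. So $\varrho$ is within $o(1)$ of an $M$-invariant function in $L^1(\nu)$, and hence within $o(1)$ of its mean $1$. Thus $\|\mu_k*\phi-\nu_k\|\to0$. The support of $\phi$ can be arbitrarily close to the identity, so the proposition follows.
\end{proof}

\section{The distribution of packets}\label{distribution}

\subsection{The space of lattices}
We identify $X_n$ with $\SL_n(\Z)\backslash G$. Two results on unipotent flows are needed. They apply to the measures $\lambda_x$ because, by Moore's theorem, these are ergodic under any unipotent one-parameter group that is nontrivial in each factor of $M$.
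\begin{itemize}
\item (Dani and Margulis \cite{DM}.) For each $\varepsilon>0$ there is a compact $\Omega\subset X_n$ with the following property. A unipotent trajectory $yu_t$ asymptotically spends a proportion at least $1-\varepsilon$ of its time in $\Omega$, unless $u_t$ preserves a proper nonzero subspace spanned by vectors of $y$.
\item (Mozes and Shah \cite[Theorem 1.1]{MS}.) Suppose that $\lambda_{x_k}$ tends to a probability measure $\lambda$, and let $S$ be the identity component of its stabilizer. Then $\lambda$ is the invariant measure on a periodic orbit $xS$. There are $g_k\to1$ with $xg_k\in x_kM$ and $g_kMg_k^{-1}\subset S$ for large $k$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
We may pass to subsequences. Choose $F$, $\Pi$ and $m$ as in \S\ref{subfield}, and put $R=\log D$. By a diagonal argument, we may assume that each $\xi\in\R^n$ lies in finitely many $\OO_k$ or in all but finitely many. Elements of the second kind lie in $F$ for large $k$, by \eqref{gap}. They form an order $\OO_\infty$ in a field of degree at most $d<n$.

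\emph{Step 1: Proposition \ref{invariant} applies.} Proposition \ref{tubes} gives hypothesis (2), and gives $(\mathrm T_I)$ whenever $I$ is not a union of blocks. If $m\ge3$, hypothesis (1) is Corollary \ref{full}.

Suppose $m=2$, and let $\mathbf 1\in\cS$ be equal to $1$ at every root. By (2) we have $J(t\mathbf 1+ts^\Pi)=J(t\mathbf 1)$, so $\kappa\cdot s^\Pi=0$. By (2), Proposition \ref{basic} and Markov's inequality, $J(t\mathbf 1)\ge nt$ for small $t$. So the exponents of the $n$ roots of $M$ have sum at least $n$, and (1) holds again.

For $x\in Y$, the orbit $xM$ is the quotient of $\SL_m(F\otimes\R)$ by a congruence subgroup of $\SL_m(F)$. The uniform spectral gap in (3) follows from property (T) if $m\ge3$. If $m=2$ it follows from the Gelbart--Jacquet bound towards the Ramanujan conjecture \cite{GJ}, which is independent of the field and the level. It therefore suffices to study $\nu_k=\int\lambda_x\,d\mu_k$.

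\emph{Step 2: the measures $\lambda_x$, for $x\in\bigcup Y_k$, form a tight family.} Let $u_t<M$ be a unipotent group as above. Suppose the exceptional case of the Dani--Margulis theorem occurs for a set of $y=xg$, $g\in M$, of positive measure. By countability, one proper nonzero subspace spanned by vectors of $x$ is preserved by $gu_tg^{-1}$ for a set of $g$ of positive measure. It is then preserved for all $g\in M$, hence by $M$. So it is a coordinate subspace. This is impossible, since a nonzero vector of $x$ has no zero coordinate. The ergodic theorem now gives $\lambda_x(\Omega)\ge1-\varepsilon$.

Consequently the laws of the random measures $\lambda_x$ converge, along a subsequence, to an $A$-invariant law $\tau$ on probability measures. The limit of the $\mu_k$ is the probability measure $\mu_\infty=\int\lambda\,d\tau(\lambda)$. Each $\lambda$ in the support of $\tau$ is a limit of measures $\lambda_{x_k}$ with $x_k\in Y_k$. Let $S\supset M$, $x$ and $g_k$ be given by the Mozes--Shah theorem.

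\emph{Step 3: the group $S$.} Attach to $\lambda$ the vector in $\wedge^{\dim S}\operatorname{Lie}S$, defined up to sign, that normalizes $xS$ to have volume one. This assignment is $A$-equivariant. By Poincar\'e recurrence, the vector is fixed by $A$ for $\tau$-almost every $\lambda$. Then $\operatorname{Lie}S$ is spanned by diagonal matrices and root spaces, and its roots sum to zero. As in the proof of Corollary \ref{full}, these roots define an equivalence relation. So $M_1\subset S\subset M_1A$, where $M_1\supset M$ is the product of the special linear groups of the classes.

Let $\mathfrak z\subset\R^n$ be the algebra of vectors constant on the classes. It is the commutant of both $M_1$ and $S$ in the matrix algebra. The stabilizer of $x$ in $S$ is a lattice, whose Zariski closure contains $M_1$ by the Borel density theorem. So $\mathfrak z$ is also the commutant of this stabilizer. It is therefore spanned by elements $\xi$ with $x\xi\subset x$.

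For such a $\xi$, the matrix $\xi_k=g_k^{-1}\xi g_k$ commutes with $M$, so it is diagonal. It preserves $xg_k\in x_kM$, so it preserves $x_k$ and lies in $\OO_k$. It has the same eigenvalues as $\xi$ and tends to $\xi$, so it equals $\xi$ for large $k$. Thus $\xi\in\OO_\infty$, and $\mathfrak z\subset\R\OO_\infty$.

\emph{Step 4: conclusion.} Let $\mathcal Z\supsetneq H$ be the centralizer of $\OO_\infty$ in $\PGL_n(\R)$. By Step 3, $\mu_\infty$ is invariant under all root groups of $\mathcal Z$. It is also $H$-invariant, so it is $\mathcal Z$-invariant. It is carried by the closed set of $\OO_\infty$-stable lattices. Two such lattices lie in the same $\mathcal Z$-orbit exactly when they are isomorphic as $\OO_\infty$-modules. The isomorphism class is locally constant, and there are finitely many classes by the Jordan--Zassenhaus theorem. So this set is a finite union of closed $\mathcal Z$-orbits, and each $H$-orbit in it lies in just one of them. This proves (i).

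If $(\OO_k)$ is strict, then always $\OO_\infty=\Z$ and $\mu_\infty=\haar$. Otherwise infinitely many $Y_k$ lie in a fixed proper closed subset. This proves (ii).
\end{proof}

\subsection{Division algebras}\label{division}
Identify $\cR\otimes\R$ with $M_n(\R)$. By Eichler's theorems, every left ideal of $\cR$ is principal and $\cR$ has a unit of reduced norm $-1$. So $\cR^\times\backslash\PGL_n(\R)=\Gamma\backslash G$, where $\Gamma$ is the group of units of reduced norm one. We view a point of this compact space as a homothety class of lattices $\Lambda=\cR g$.

On a periodic orbit, the diagonal matrices in $g^{-1}\cR g$ form an order $\OO$, of discriminant $D$, in a field $K$. Invertible $\OO$-ideals act by $\Lambda\mapsto\Lambda\mathfrak a$. The images of one periodic orbit form its packet $\PP$. This action preserves $\mu_\PP$, and $\vol(\PP)\lesssim D^{1/2}$. The argument below adapts the Hecke return method of Bourgain and Lindenstrauss \cite{BL} and Silberman and Venkatesh \cite{SV}.

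\begin{proof}[Proof of Theorem \ref{compact}]
Let $r=D^{-t}$ with $t$ small, and let $Q=r^{-1/C}$ with $C=C(n)$ large. Consider the primes $p\le Q$ that are norms from $K$ and do not divide $D\disc\cR$. For each, choose an invertible ideal $\p$ of $\OO$ of norm $p$. There are $\gg Q^c$ of these. We claim that, for any $x=\Gamma g_0$ and $\Lambda=\cR g\in\PP$, only $O(\log D)$ of them satisfy $\Lambda\p\in xT_I(r)$. Integrating over $\Lambda$ then gives $\mu_\PP(xT_I(r))\ll Q^{-c}\log D$. Since $\mu_Y\lesssim\mu_\PP$, Theorem \ref{criterion} applies.

To prove the claim, take $g$ and $g_0$ in a fixed compact set. For each $\p$ in question, write $\Lambda\p=\cR\gamma_pg$, where $\gamma_p\in\cR$ has reduced norm $p$ and $p^{-1/n}\gamma_pg\in g_0T_I(r)$. Fix one such prime $p_0$, and put $\beta_p=p_0\gamma_{p_0}^{-1}\gamma_p\in\cR$. Words of length at most $n^2$ in the $\beta_p$ span the algebra $E$ that they generate. These words have size $Q^{O(1)}$ and lie within $Q^{O(1)}r$ of the commutant of $ge_Ig^{-1}$. In a basis of $\cR$, any $n^2$ of them have an integer determinant of size $Q^{O(1)}r<1$. So $E$ is a proper subalgebra.

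By the double centralizer theorem and Cramer's rule, some $z\in\cR\setminus\Z$ of size $Q^{O(1)}$ commutes with $E$. For small $t$, \eqref{primitive} shows that $z\notin gKg^{-1}$. So $z$ fails to commute with some $\xi\in g\OO g^{-1}$ of size $O(D^{1/2})$.

For $p\ne p_0$, the element $\beta_p$ and the ideal $g\p g^{-1}$ generate the same left ideal of $\cR/p\cR\cong M_n(\mathbb F_p)$. This left ideal is the annihilator of a line, and it is stable under right multiplication by $z$ and by $\xi$. Both elements therefore preserve the line. So $p$ divides the reduced norm of $z\xi-\xi z$, which is a nonzero integer of size $D^{O(1)}$. The claim follows.
\end{proof}

\section{Large subcollections which lose mass}\label{examples}

We use orders of small regulator, of the kind introduced by Ankeny, Brauer and Chowla \cite{ABC}. Proposition \ref{pairs} will show that many orbits in their packets go far into the cusp.

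\begin{proof}[Proof of Theorem \ref{sharp}]
Fix a small $\eta>0$ with $\rho<1/2-2\eta$. Let $T$ be a large integer, and choose integers $a_i\in(2iT,(2i+1)T]$ for $1\le i\le n$. The polynomial $\prod_i(x-a_i)-1$ is irreducible, by a classical theorem of Schur. Its roots $\theta_i=a_i+O(T^{1-n})$ are real. Put $\OO=L=\Z[\theta]$, so that $D\asymp T^{n(n-1)}$, and let $\PP$ be the packet of $L$.

An element $\xi\in\OO\setminus\Z$ is an integral polynomial in $\theta$ of some degree $1\le e<n$. Its leading coefficient is a divided difference of $e+1$ coordinates of $\xi$, so $|\xi|\gg T^e$. Hence these orders form a strict sequence as $T\to\infty$. The unit $\theta-a_i$ has one coordinate of size $\asymp T^{1-n}$ and all others of size $\asymp T$. So the logarithms of these units span a lattice of full rank with a fundamental domain of diameter $O(\log D)$.

Put $Q=T^{(1/2-\eta)(n-1)/n}$, and let $p\in[Q,2Q]$ be prime. The congruence $\prod(x-a_i)\equiv1$ has $p(p-1)^{n-1}$ solutions $(x,a)$ modulo $p$, and at most $n$ for each $a$. So the polynomial has a root modulo $p$ for a proportion $\gg1$ of our choices of $a$. Choose $a$ so that this happens for $\gg Q/\log Q$ primes, and discard those dividing $D$. Products of $n^2$ prime ideals of degree one above the remaining primes give $D^{1/2-\eta-o(1)}$ ideals, prime to $f$ and of norm $\asymp D^{1/2-\eta}$.

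Let $\cN(\Lambda)$ count the good vectors of length at most $D^{-\eta/(2n)}$. In \eqref{unfold}, each of our ideals contributes $\gg1/\vol(\PP)$ to the mean of $\cN$. Thus $\int\cN\,d\mu_\PP\ge D^{-\eta-o(1)}$. Poisson summation with the function $\varphi_0$ of \S\ref{subfield} gives
\[
\cN(\Lambda)\ll\#\{v^*\in\Lambda^*:|v^*|\le1\}.
\]
By Minkowski's theorem we may omit $v^*=0$ from this count. Proposition \ref{pairs}, applied to $\varphi_0$, now gives $\int\cN^2\,d\mu_\PP\lesssim1$. By the Cauchy--Schwarz inequality,
\[
\mu_\PP(\cN>0)\ge D^{-2\eta-o(1)}.
\]

Let $Y$ be the union of the orbits that meet $\{\cN>0\}$. Then $\vol(Y)\ge D^\rho$ for large $T$. Each orbit in $Y$ contains the image of a ball in $A$, of radius $\gg\eta\log D$, on which the lattice has a nonzero vector of length at most $D^{-\eta/(4n)}$. By the bound on the units, $O(\eta^{1-n})$ translates of this image cover the orbit. So a proportion $\gg\eta^{n-1}$ of $\mu_Y$ leaves every compact set as $T\to\infty$.
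\end{proof}

\end{document}
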